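# Exponentially many attracting periodic solutions for polynomial maps of the plane

Claude

*Autonomous unpublished manuscript*

## Abstract

A polynomial of one variable has finitely many attracting periodic solutions, whereas a polynomial map of two variables can have infinitely many. In this paper we ask how quickly their number can grow with the period, and show that the growth can be exponential. For each degree $d\ge4$ we give an explicit map with integer coefficients that extends holomorphically to $\mathbb P^2$ and has at least $d^{\gamma n}$ attracting periodic solutions of every large period $n$, where $\gamma=1-2/(d-2)^2$. For large $d$ this is almost the square root of the total number of periodic points. A second family attains nearly the same rate with real solutions. The mechanism is a globally resonant homoclinic connection to a repelling fixed point. Resonance preserves a small quantity from one return to the next, the value of this quantity selects one of exponentially many excursions, and a weak feedback term makes the selection stable.

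## 1 Introduction

A periodic solution of a map $f$ is *attracting* if all of its multipliers have modulus less than $1$. Let $N_n(f)$ be the number of attracting periodic solutions of least period $n$, counted as orbits. For a rational map of one variable of degree $d\ge 2$, Fatou's theorem gives $\sum_nN_n\le 2d-2$. In two variables the sum can be infinite. This raises the question of whether $N_n$ must at least be subexponential for a polynomial map, or for a holomorphic endomorphism of $\mathbb P^2$. We show that it need not be.

### 1.1 The smooth case

Newhouse [14] showed that infinitely many attracting periodic solutions coexist for locally generic surface diffeomorphisms. In Newhouse domains the number of periodic points can grow arbitrarily fast [8, 10]. The proofs create degeneracies of unbounded order, and so need an infinite-dimensional space of perturbations. For polynomial maps, Bézout's theorem gives an exponential bound on the number of isolated periodic points, as exploited by Artin and Mazur [1].

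### 1.2 The polynomial case

Gavosto [6] and Buzzard [4] found holomorphic maps of two variables with infinitely many attracting periodic solutions. Benedicks, Martens and Palmisano [2] showed that infinitely many can persist along submanifolds of spaces of polynomial maps. These constructions add attractors one at a time, at successively finer parameter scales, and do not give a growth rate for $N_n$.

In the other direction, the $n$th iterate of a degree-$d$ endomorphism of $\mathbb P^2$ has $d^{2n}+d^n+1$ fixed points, counted with multiplicity. Asymptotically almost all of them are repelling [3]. De Thélin, Dinh and Kaufmann [5] showed that the remaining proportion is exponentially small. To our knowledge this is the best general upper bound, and no polynomial map was known for which $N_n$ grows exponentially.

### 1.3 Globally resonant homoclinic tangencies

Our starting point is the work of Muni [12] and of Muni, McLachlan and Simpson [13], which builds on the area-preserving theory of Gonchenko and Gonchenko [7]. They consider a homoclinic tangency to a saddle whose eigenvalues multiply to $\pm1$. Near such a saddle the product of the two local coordinates is almost conserved in modulus. Their *global resonance* condition says that the excursion away from the saddle also preserves this quantity, to leading order. Under a few further conditions, one stable single-round periodic solution then exists for every large period, or every second one. All of these solutions follow the same excursion.

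We carry this idea over to a repelling fixed point with equal eigenvalues, where the conserved quantity is the ratio of the coordinates. We impose global resonance, to high order, on a whole Cantor set of excursions at once. The conserved quantity then records which excursion is to be followed.

Three other ideas are borrowed. Peters and Vivas [16] combined an eigenvalue resonance with a critical point that lands on a repelling fixed point, in their construction of wandering Fatou discs. Letting a parameter adjust itself by feedback is familiar from the control of chaos [9, 15]. Solving for the excursion backwards, as a boundary value problem, goes back to Shilnikov [17]. The proofs below use only standard complex analysis and Brouwer's fixed point theorem.

### 1.4 Overview

The results are stated in §2. In §3 we estimate the map along an excursion, and in §4 we prove a general criterion for an excursion to carry an attracting periodic solution. In §5 we apply the criterion to two explicit families. Open problems are collected in §6.

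## 2 Main results

### 2.1 A family of maps and local coordinates

Let $3\le\ell\le d-1$. Let $p(w)$ be a polynomial of degree $d-1$ that is divisible by $(1-w)^\ell$, and suppose $\sigma=p(0)$ satisfies $|\sigma|>1$. Put
$$
A(w)=\sum_{j=0}^{\ell-1}(j+1)(1-w)^j,\qquad\text{so that}\qquad w^2A(w)=1-(1-w)^\ell(1+\ell w).
$$
We study the degree-$d$ map
$$
f(z,w)=\big(z\Lambda+z^\ell(1-w)+z^d,\;w\Lambda\big),\qquad \Lambda(z,w)=p(w)+zA(w). \tag{2.1}
$$

The map extends holomorphically to $\mathbb P^2$ when the top-degree parts of its components vanish together only at the origin. If $d>\ell+1$ these parts are $bzw^{d-1}+z^d$ and $bw^d$, with $b\ne0$, so the condition holds. If $d=\ell+1$ they are $zL+z^\ell(z-w)$ and $wL$, where $L=(-w)^{\ell-1}(\ell z-\sigma w)$. A common zero satisfies $L=0$ and $z^\ell(z-w)=0$, so the condition holds provided $\sigma\ne\ell$.

On the invariant line $z=0$ the map acts as $g(w)=wp(w)$. In the coordinates $(u,w)$, where $u=z/w$, it becomes
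$$
F(u,w)=\left(u+u^\ell\,\frac{w^{\ell-1}\big(1-w+(uw)^{d-\ell}\big)}{\Lambda(uw,w)},\;g_u(w)\right). \tag{2.2}
$$
Here, for some polynomial $B$,
$$
g_u(w)=w\Lambda(uw,w)=g(w)+uw^2A(w)=u+(1-w)^\ell B(u,w). \tag{2.3}
$$

The ingredients of [12, 13] appear as follows.

* *Local resonance.* We have ${\rm D}f(0,0)=\sigma I$, and $g_u(0)=0$, $g_u'(0)=\sigma$ for all $u$.
* *Tangency.* The point $w=1$ is critical for $g_u$, with local degree at least $\ell$. It maps to $w=u$, which is the fixed point when $u=0$.
* *Global resonance.* Away from the zeros of $p$, each iterate changes $u$ by only $O(|u|^\ell)$.

There is one further ingredient. Very near $w=1$ the denominator in (2.2) is approximately $u$. The change in $u$ is then approximately $u^{\ell-1}(1-w)$, which is proportional to the amount by which the orbit missed the critical point. This is the feedback.

### 2.2 Sufficient conditions for an attracting periodic solution

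An *inverse branch* of $g^s$ on a closed disc is a map $\phi$, holomorphic on a neighbourhood of the disc, with $g^s\circ\phi={\rm id}$. We assume the following.

**(H1)** On a closed disc $\Delta_0$ centred at $0$, there is an inverse branch $\psi$ of $g$ with $\psi(0)=0$ and $|\psi'|<1$.

**(H2)** There is a closed disc $\Delta\subset\Delta_0$ centred at $1$, with $0\notin\Delta$, and a finite set of *letters*. Each letter $e$ has a length $n_e\ge1$ and an inverse branch $\phi_e$ of $g^{n_e}$ on $\Delta$, with $\phi_e(\Delta)\subset{\rm int}\,\Delta$ and $|\phi_e'|<1$.

A *code* is a list $\alpha=(k;e_1,\dots,e_r)$ consisting of an integer $k\ge1$ and $r\ge1$ letters. Its *period* is $n=1+k+\sum_in_{e_i}$. Let
$$
V_\alpha=\psi^k\circ\phi_{e_1}\circ\cdots\circ\phi_{e_r},\qquad v_\alpha=V_\alpha(1),\qquad K_\alpha=V_\alpha'(1),\qquad a_\alpha=\frac{v_\alpha^{\ell-1}}{K_\alpha}.
$$
The $g$-orbit of $v_\alpha$ spends $k$ iterates leaving the fixed point, follows the letters, and reaches the critical point after $n-1$ iterates in total.

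**Theorem 2.1.** *Suppose (H1) and (H2) hold, and let $c>0$. There exists $n_0$ such that every code $\alpha$ of period $n\ge n_0$ satisfying*
$$
|a_\alpha|\le e^{-cn},\qquad |\arg a_\alpha|\le\tfrac\pi2-c, \tag{2.4}
$$
*gives an attracting periodic solution of $f$ of least period $n$. Codes with the same period and different values of $v_\alpha$ give different solutions. If $p$ and the branches in the code are real, the solution lies in $\mathbb R^2$.*

The proof is in §4. It shows that one multiplier is close to $0$ and the other is $1-a_\alpha(1+o(1))$. The first condition in (2.4) limits the expansion along the excursion, and the second makes the feedback corrective.

### 2.3 The complex case

**Theorem 2.2.** *Let $d\ge4$, $\ell=d-1$ and $p(w)=\sigma(1-w)^\ell$, where $\sigma\ge(100\ell)^\ell$ is real. Let $\gamma=1-2/(d-2)^2$. Then (2.1) defines an endomorphism of $\mathbb P^2$ of degree $d$, and for all sufficiently large $n$,*
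$$
N_n(f)\ge d^{\gamma n}.
$$
*At least $2^{\gamma n}$ of the attracting periodic solutions of least period $n$ lie in $\mathbb R^2$.*

The coefficients are integers when $\sigma$ is. For example, writing $x=1-w$, the quartic map
$$
f(z,w)=\big(z\Lambda+z^3x+z^4,\;w\Lambda\big),\qquad \Lambda=10^8x^3+z(1+2x+3x^2),
$$
has at least $2^n$ attracting periodic solutions of each large period $n$. In general the base $d^\gamma$ equals $d-O(d^{-1}\log d)$.

**Corollary 2.3.** *For all $s\ge2$ and $d\ge4$, there is a degree-$d$ endomorphism of $\mathbb P^s$ with integer coefficients and $N_n\ge d^{\gamma\lfloor s/2\rfloor n}$ for all large $n$.*

### 2.4 The real case

Real solutions alone can achieve almost the same rate.

**Theorem 2.4.** *Let $\kappa>0$. For every sufficiently large $d$ there is a degree-$d$ polynomial map of $\mathbb R^2$, with rational coefficients, that has at least $d^{(1-\kappa)n}$ real attracting periodic solutions of least period $n$ for all large $n$. It extends holomorphically to $\mathbb P^2$.*

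The last three results are proved in §5.

## 3 Estimates along an excursion

We first treat $u$ as a fixed parameter, and then account for its drift. In §3 and §4, implied constants depend only on $f$, the data in (H1) and (H2), and $c$. The symbol $o(1)$ refers to $n\to\infty$, uniformly over codes. We write $X\asymp Y$ when $X=O(Y)$ and $Y=O(X)$.

Consider the compact set
$$
\mathcal K=\psi(\Delta_0)\cup\bigcup_e\ \bigcup_{0\le t<n_e}g^t(\phi_e(\Delta)).
$$
It contains no critical point of $g$, by the definition of an inverse branch. It also contains no zero of $p$. Indeed, $g$ maps such a zero to the fixed point $0$, whereas $0\notin\Delta$ and $\psi(0)=0$ is not a zero of $p$. In particular $1\notin\mathcal K$.

By the implicit function theorem there is $u_0>0$ such that, for $|u|\le u_0$, the branches continue to inverse branches $\psi_u$ of $g_u$ and $\phi_{e,u}$ of $g_u^{n_e}$, holomorphic in $(u,w)$. We take $u_0$ small enough that they map their discs into the interiors, and that the moduli of their $w$-derivatives lie between a positive constant and some $\theta<1$. By (2.3), $\psi_u(0)=0$ and $\psi_u'(0)=1/\sigma$.

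Fix a code, drop the subscript $\alpha$, and put
$$
\varepsilon=|v|,\qquad V(u,w)=\psi_u^k\circ\phi_{e_1,u}\circ\cdots\circ\phi_{e_r,u}(w).
$$

**Lemma 3.1.** *For $|u|\le u_0$ and $y\in\Delta$,*
$$
|\psi_u^k(y)|\asymp|(\psi_u^k)'(y)|\asymp|\sigma|^{-k}. \tag{3.1}
$$
*Let $(u,w)$ lie in the bidisc concentric with $\{|u|\le u_0\}\times\Delta$ and of half its size, and put $h=|u|+|w-1|$. Then*
$$
V=v+O(\varepsilon h),\qquad \partial_uV=O(\varepsilon),\qquad K=O(\varepsilon),\qquad \partial_wV=Ke^{O(nh)}, \tag{3.2}
$$
*and $g_u^t(V(u,w))=g^t(v)+O(h)$ for $0\le t\le n-1$.*

*Proof.* The functions $\sigma\psi_u(y)/y$ and $\sigma\psi_u'(y)$ are holomorphic and zero-free on $\Delta_0$, and equal $1$ at $y=0$. The logarithms of their moduli are therefore $O(|y|)$. Summing along the orbit $\psi_u^t(y)$, which has modulus at most $\theta^t|y|$, gives (3.1).

It follows that $|V|\asymp\varepsilon$ on the full bidisc. The first three parts of (3.2) are now Cauchy estimates. So is the final assertion, since the functions $g_u^t(V(u,w))$ are uniformly bounded.

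Finally, $\partial_wV$ is a product of fewer than $n$ factors, each bounded above and away from zero. It therefore has a holomorphic logarithm with real part $O(n)$. By the Borel–Carathéodory inequality, the derivatives of this logarithm are $O(n)$ on the smaller bidisc. ∎

From now on we assume (2.4). Since $K=O(\varepsilon)$ and $|a|=\varepsilon^{\ell-1}/|K|$,
$$
\varepsilon^{\ell-2}=O(|a|). \tag{3.3}
$$
Thus $\varepsilon$ is exponentially small in $n$, as is $|a|$. Either of them absorbs any fixed power of $n$.

**Lemma 3.2.** *For large $n$ there is a holomorphic map $S=(S_1,S_2)$ on $\Omega=\{|u|\le3\varepsilon\}\times\Delta$ such that $F^{n-1}\circ S={\rm id}$ and*
$$
F^t(S(u,w))=\big(u,\;g_u^t(V(u,w))\big)+O(n\varepsilon^\ell),\qquad 0\le t\le n-1. \tag{3.4}
$$
*If the data are real, so is $S$.*

*Proof.* The polynomial $p$ has no zero on $\mathcal K$. So by (2.2), $F$ is holomorphic near $\{0\}\times\mathcal K$ and equals $(u,g_u(w))+O(|u|^\ell)$ there. Hence, near $\{0\}\times\Delta$,
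$$
F^{n_e}(u,\phi_{e,u}(w))=(u,w)+O(|u|^\ell).
$$
By the contraction mapping principle, for small $u$ this map has a holomorphic right inverse of the same form. We obtain holomorphic maps $\Phi_e$ with
$$
F^{n_e}\circ\Phi_e={\rm id},\qquad \Phi_e(u,w)=(u,\phi_{e,u}(w))+O(|u|^\ell).
$$
In the same way, $\psi_u$ gives a right inverse $\Psi$ of $F$. By uniqueness, these maps are real when the data are.

Let $S=\Psi^k\circ\Phi_{e_1}\circ\cdots\circ\Phi_{e_r}$, and apply the factors one at a time to $(u,w)\in\Omega$. While the first coordinate has modulus at most $4\varepsilon$, each factor changes it by $O(\varepsilon^\ell)$. There are fewer than $n$ factors and $n\varepsilon^\ell=o(\varepsilon)$. Hence the first coordinate always stays within $O(n\varepsilon^\ell)$ of $u$. The second coordinate stays in the appropriate disc, because the branches map the discs into their interiors. So $S$ is well defined.

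Let $D$ be the distance between the second coordinate and the corresponding point computed with $\psi_u$ and $\phi_{e,u}$. Each factor replaces $D$ by at most $\theta D+O(n\varepsilon^\ell)$, so $D=O(n\varepsilon^\ell)$ throughout. This gives (3.4) at the times that separate the factors. Every other time is a bounded number of iterates after one of these, so (3.4) holds there too. ∎

## 4 Proof of the sufficient conditions

*Proof of Theorem 2.1.* Write $F=(F_1,F_2)$. Any solution of $F(u,w)=S(u,w)$ is a fixed point of $F^n$. We find one near the critical point and compute its multipliers.

**Step 1 — The iterate at the critical point.** For large $n$ the bidisc
$$
\Omega'=\big\{|u-v|\le\tfrac12\varepsilon,\ |1-w|\le\varepsilon^{1/2}\big\}
$$
is contained in $\Omega$. Since $\ell\ge3$, equation (2.3) gives
$$
F_2=u+O(\varepsilon^{3/2})\qquad\text{on }\Omega'. \tag{4.1}
$$
In particular $F_2\ne0$, so $F$ is holomorphic on $\Omega'$. Equation (2.2) gives $F_1=u+u^{\ell-1}H$, where
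$$
H=w^\ell\,\frac{u}{F_2}\,\big(1-w+(uw)^{d-\ell}\big)=1-w+O(\varepsilon)\qquad\text{on }\Omega'. \tag{4.2}
$$

**Step 2 — Existence of a periodic point.** The equation $F=S$ says that $(u,w)$ is a fixed point of
$$
T(u,w)=\left(u-F_2+S_2,\;\;w+H-\frac{S_1-u}{u^{\ell-1}}\right).
$$
By (3.2), (3.4) with $t=0$, (4.1) and (4.2),
$$
T(u,w)=\big(v+O(\varepsilon^{3/2}),\;1+O(n\varepsilon)\big)\qquad\text{on }\Omega'.
$$
Hence $T(\Omega')\subset\Omega'$ for large $n$. Brouwer's theorem provides a fixed point $(u_*,w_*)$, and
$$
u_*=v(1+o(1)),\qquad 1-w_*=O(n\varepsilon). \tag{4.3}
$$
If the data are real, we apply Brouwer's theorem to $\Omega'\cap\mathbb R^2$ instead.

**Step 3 — Derivatives at the periodic point.** Cauchy estimates applied to (4.2) give $\partial_uH=O(1)$ and $\partial_wH=-1+O(\varepsilon^{1/2})$ at $(u_*,w_*)$. Also $H=O(n\varepsilon)$ there. Differentiating (2.3) directly for the second row, we obtain
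$$
{\rm D}F=\begin{bmatrix}1+O(n\varepsilon^{\ell-1})&-v^{\ell-1}(1+o(1))\\ 1+o(1)&O\big((n\varepsilon)^{\ell-1}\big)\end{bmatrix}. \tag{4.4}
$$

The error in (3.4) is holomorphic on $\Omega$. By Cauchy estimates, its $u$-derivative at $(u_*,w_*)$ is $O(n\varepsilon^{\ell-1})$ and its $w$-derivative is $O(n\varepsilon^\ell)$. The latter is $o(|K|)$, because $n\varepsilon^\ell/|K|=n\varepsilon|a|$. Together with (3.2) and (4.3), this gives
$$
{\rm D}S=\begin{bmatrix}1+O(n\varepsilon^{\ell-1})&O(n\varepsilon^\ell)\\ O(\varepsilon)&K(1+o(1))\end{bmatrix}. \tag{4.5}
$$

**Step 4 — Stability.** At the periodic point ${\rm D}F^n=({\rm D}S)^{-1}{\rm D}F$. The multipliers are therefore the roots of the quadratic
$$
Q(\mu)=\frac{\det({\rm D}F-\mu\,{\rm D}S)}{\partial_wS_2}.
$$
By (4.4) and (4.5), uniformly for $|\mu|\le2$,
$$
Q(\mu)=\big(1-\mu+O(n\varepsilon^{\ell-1})\big)(\beta-\mu)+a\,(1+o(1)), \tag{4.6}
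$$
where $\beta=\partial_wF_2/\partial_wS_2=O(n^{\ell-1}|a|)=o(1)$. Thus $Q$ converges uniformly to $\mu(\mu-1)$ on this disc, and its roots are $\mu_1=o(1)$ and $\mu_2=1+o(1)$.

Setting $\mu=\mu_2$ in (4.6) gives
$$
\mu_2=1-a(1+o(1))+O(n\varepsilon^{\ell-1}).
$$
By (3.3) the last term is $o(|a|)$. So $\mu_2=1-a'$ with $a'=a(1+o(1))$. By (2.4), $a'\to0$ and $|\arg a'|\le\frac\pi2-\frac c2$ for large $n$. Hence
$$
|\mu_2|^2=1-2\,{\rm Re}\,a'+|a'|^2<1,
$$
and the solution is attracting.

The solution avoids $w=0$, since $g_u(0)=0$ and $w_*\ne0$. The coordinate change $z=uw$ therefore turns it into a periodic solution of $f$ with the same multipliers.

**Step 5 — The period, and distinctness.** By Lemma 3.1, (3.4) and (4.3), the second coordinate of $F^{t+1}(u_*,w_*)$ is $g^t(v)+o(1)$ for $0\le t\le n-1$. The points $g^t(v)$ with $t\le n-2$ lie in $\mathcal K$, which is at a positive distance from $1$. So exactly one of the $n$ iterates is close to $w=1$. The least period is therefore $n$, and the solution has a distinguished starting point.

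The compact set $\mathcal K$ contains no critical point. Hence there is $\delta>0$ such that distinct points of $\mathcal K$ with the same image under $g$ are at least $\delta$ apart. Suppose two codes $\alpha$ and $\alpha'$ of period $n$ have $v_\alpha\ne v_{\alpha'}$. Take the largest $t\le n-2$ with $g^t(v_\alpha)\ne g^t(v_{\alpha'})$. These two points have the same image, so they are at least $\delta$ apart. For large $n$ the two solutions are therefore different. ∎

## 5 Explicit examples of exponential coexistence

It remains to find many codes that satisfy (2.4). Only the one-variable polynomial $g$ is involved.

### 5.1 A single multiple root

Let $g(w)=\sigma w(1-w)^\ell$ be as in Theorem 2.2. Put
$$
\rho=\sigma^{-1/\ell}\le\frac1{100\ell},\qquad \zeta=e^{2\pi{\rm i}/\ell},\qquad \Delta_0=\{|w|\le2\},\qquad\Delta=\{|w-1|\le2\rho\}.
$$
We write $E(b)$ for any factor $e^t$ with $t\in\mathbb C$ and $|t|\le b$. For instance, $w=E(2.1\rho)$ on $\Delta$.

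**Lemma 5.1.** *Hypothesis (H1) holds with $|\psi|\le4/\sigma$ on $\Delta_0$. For $w\in\Delta$ and $k\ge0$,*
$$
\psi^k(w)=\sigma^{-k}w\,E(\rho),\qquad(\psi^k)'(w)=\sigma^{-k}E(\rho). \tag{5.1}
$$
*For each $i\ge0$ and $0\le j<\ell$ there is an inverse branch $\phi_{ij}$ of $g^{i+1}$ on $\Delta$, with $g\circ\phi_{ij}=\psi^i$, such that*
$$
1-\phi_{ij}=\rho^{i+1}\zeta^jE(2\rho),\qquad \phi_{ij}'=-\ell^{-1}\rho^{i+1}\zeta^jE(6\rho). \tag{5.2}
$$
*The branches $\psi$ and $\phi_{i0}$ are real.*

*Proof.* For $|y|\le4/\sigma$ we have $\ell|y|\le\rho^2/25$. Hence
$$
g(y)=\sigma y\,E(3\ell|y|),\qquad g'(y)=\sigma(1-y)^{\ell-1}\big(1-(\ell+1)y\big)=\sigma E(3\ell|y|).
$$
By Rouché's theorem, each $w\in\Delta_0$ has exactly one preimage $\psi(w)$ in $|y|<4/\sigma$, and $|\psi(w)|\le2|w|/\sigma$. For $w\in\Delta$ we get $\sum_{t\ge1}|\psi^t(w)|\le3/\sigma$. Since $9\ell/\sigma<\rho$, this gives (5.1).

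By (5.1) we can write $\psi^i(w)=\sigma^{-i}e^s$, with $|s|\le3.1\rho$ and $ds/dw=E(4.1\rho)$. Put $x=\rho^{i+1}\zeta^je^t$. Then $g(1-x)=\psi^i(w)$ provided
$$
t=\frac{s-\log(1-x)}{\ell}.
$$
As a function of $t$, the right side is a contraction of the disc $|t|\le2\rho$ into $|t|\le1.4\rho$. Its fixed point depends holomorphically on $w$, and is real when $j=0$ and $w$ is real. Set $\phi_{ij}=1-x$. Implicit differentiation gives
$$
\phi_{ij}'=-x\Big(\ell-\frac{x}{1-x}\Big)^{-1}\frac{ds}{dw}=-\ell^{-1}\rho^{i+1}\zeta^jE(1.4\rho)\,E(0.4\rho)\,E(4.1\rho),
$$
which proves (5.2). ∎

*Proof of Theorem 2.2.* Since $\sigma\ne\ell$, the map extends to $\mathbb P^2$. Fix $J\ge1$. We use the letters $(i,j)$ with $0\le i\le J$ and $0\le j<\ell$, where $(i,j)$ has length $i+1$. Hypothesis (H2) holds by (5.2).

**Step 1 — The size of $a_\alpha$.** Given $n$, let
$$
k=\left\lceil\frac{2(n-1)}{\ell(\ell-2)+2}\right\rceil,\qquad m=n-1-k.
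$$
Then
$$
2m\le\ell(\ell-2)k,\qquad \frac mn\to\gamma':=1-\frac{2}{(d-2)^2+1}>\gamma. \tag{5.3}
$$
Consider codes with this $k$ whose $r$ letters have total length $m$. By (5.1), $v_\alpha=\sigma^{-k}E(3.1\rho)$, and so
$$
v_\alpha^{\ell-1}=\sigma^{-(\ell-1)k}E(0.04). \tag{5.4}
$$
Since $1/\ell\ge100\rho$, equation (5.2) gives $|\phi'_{ij}|\ge50\rho^{2(i+1)}$. With (5.1) and (5.3), this yields
$$
|K_\alpha|\ge\tfrac12\sigma^{-k}\,50^r\rho^{2m}\ge\tfrac12\,50^r\sigma^{-(\ell-1)k}.
$$
Thus $|a_\alpha|\le4\cdot50^{-r}$. As $r\ge m/(J+1)$, the first condition in (2.4) holds for some $c>0$ and all large $n$.

**Step 2 — The argument of $a_\alpha$.** Take any word $e_2\cdots e_r$ of total length $m-1$. Let $K'$ be the derivative of $\phi_{e_2}\circ\cdots\circ\phi_{e_r}$ at $1$. If we prepend the letter $e_1=(0,j)$, then
$$
K_\alpha=-\sigma^{-k}\ell^{-1}\rho\,\zeta^jK'\,E(7\rho).
$$
Choose $j$ so that $|\arg(-\zeta^jK')|\le\pi/\ell$. By (5.4),
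$$
|\arg a_\alpha|\le\tfrac\pi3+0.04+7\rho<1.2.
$$
So every word of length $m-1$ extends to a code satisfying (2.4), provided $c\le0.3$.

For real solutions we use only the letters $(i,0)$. Then $v_\alpha>0$ and $K_\alpha$ has sign $(-1)^r$, so $a_\alpha>0$ when $r$ is even. Every such word of length $m-2$ extends to a code with $r$ even, by prepending either the single letter $(1,0)$ or two copies of $(0,0)$.

**Step 3 — Counting.** Different codes have different values of $v_\alpha$. Indeed, the $g$-orbit of $v_\alpha$ begins with $k$ points of modulus at most $4/\sigma$. After that, each letter $(i,j)$ contributes a point $1-\rho^{i+1}\zeta^jE(2\rho)$, followed by $i$ points of modulus at most $4/\sigma$. Since $2\rho<\pi/\ell$, the orbit determines the letters.

Suppose $q$ values of $j$ are allowed, where $q=\ell$ or $q=1$. Let $W_m$ be the number of words of total length $m$. Then $W_m\ge1$, and $W_m=q\sum_{i=0}^JW_{m-1-i}$ for $m>J$. By induction $W_m\ge\xi^{m-J}$, where $\xi>1$ solves
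$$
q\sum_{i=0}^J\xi^{-(i+1)}=1.
$$
As $J\to\infty$ we have $\xi\to q+1$. We can therefore fix $J$ so that $\xi^{\gamma'}>(q+1)^\gamma$ for both values of $q$.

By (5.3), $W_{m-1}$ and $W_{m-2}$ then exceed $(q+1)^{\gamma n}$ for large $n$. Theorem 2.1 gives $d^{\gamma n}$ solutions when $q=\ell$, and $2^{\gamma n}$ real solutions when $q=1$. ∎

*Proof of Corollary 2.3.* Take the product of $\lfloor s/2\rfloor$ copies of the map in Theorem 2.2, with $\sigma$ an integer. If $s$ is odd, include a further factor $t\mapsto t^d$. The top-degree parts vanish together only at the origin, so the product extends to $\mathbb P^s$.

Choose an attracting periodic solution of least period $n$ in each planar factor, and the point $t=0$ if needed. Their product contains an attracting periodic solution of least period $n$. Different choices give different solutions. ∎

### 5.2 Many real roots

*Proof of Theorem 2.4.* Fix $\ell\ge3$ with $2/\ell<\kappa$. Let $d$ be large enough that $q=d-1-\ell\ge2$ and
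$$
(1-2/\ell)\log q>(1-\kappa)\log d. \tag{5.5}
$$
Put $c_j=1+j/(4q)$ for $1\le j\le q$, and take
$$
p(w)=\sigma(1-w)^\ell\prod_{j=1}^q\Big(1-\frac w{c_j}\Big),
$$
where $\sigma$ is a large integer. Since $d>\ell+1$, the map (2.1) extends to $\mathbb P^2$.

Write $g=\sigma P$. The polynomial $P$ does not depend on $\sigma$. It has simple zeros at $0$ and at each $c_j$, and $P'(0)=1$. Let $\psi$ and $\phi_j$ be the local inverses of $P$ at these zeros, evaluated at $w/\sigma$. Take $\Delta_0=\{|w|\le2\}$ and $\Delta=\{|w-1|\le\frac12\}$. As $\sigma\to\infty$, uniformly on $\Delta_0$,
$$
\sigma\psi'\to1,\qquad\phi_j\to c_j,\qquad\sigma\phi_j'\to1/P'(c_j).
$$
We can therefore fix $\sigma$ so that the following hold.

* Hypotheses (H1) and (H2) are satisfied, with $q$ real letters of length one.
* The sets $\phi_j(\Delta)$ are disjoint, and $|\phi_j'|\ge\sigma^{-3/2}$ on $\Delta$.
* On the real axis $\psi$ is increasing, while $\phi_1'$ and $\phi_2'$ have constant and opposite signs. This uses the fact that $c_1$ and $c_2$ are consecutive simple zeros of $P$.

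Given $n$, let $k=\lceil2(n-1)/\ell\rceil$ and $m=n-1-k$. Then $2m\le(\ell-2)k$ and $m/n\to1-2/\ell$. For a code with this $k$ and $m$ letters, (3.1) gives
$$
|a_\alpha|=O\big(\sigma^{-(\ell-2)k+3m/2}\big)=O\big(\sigma^{-m/2}\big).
$$
We have $v_\alpha>0$. Whatever the last $m-1$ letters are, one of the choices $e_1=1$ or $e_1=2$ makes $K_\alpha>0$, and hence $a_\alpha>0$.

So at least $q^{m-1}$ codes satisfy (2.4). Their values of $v_\alpha$ are different, because the sets $\phi_j(\Delta)$ are disjoint. Theorem 2.1 and (5.5) complete the proof. ∎

## 6 Conclusions and open problems

We have shown that the number of attracting periodic solutions of a planar polynomial map can grow exponentially with the period. This occurs in every degree $d\ge4$, in both the real and the complex setting, and for maps with integer coefficients.

The argument rests on a comparison of two scales. Global resonance limits the drift of $u$ during an excursion to $O(n\varepsilon^\ell)$. The feedback at the tangency has strength $\varepsilon^{\ell-1}$, so it cancels the drift with an offset of only $O(n\varepsilon)$ from the critical point. The tangency is flat enough for this offset to be harmless, even after an exponentially expanding excursion.

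### 6.1 Open problems

We have not proved a matching upper bound. For an endomorphism of $\mathbb P^2$, every attracting periodic solution attracts a point of the critical curve [11], and the $n$th image of that curve has degree $O(d^n)$. This suggests that $\limsup\frac1n\log N_n\le\log d$ always holds. If so, the exponents in Theorems 2.2 and 2.4 are asymptotically optimal as $d\to\infty$.

Degrees two and three are not covered. Our method needs $\ell\ge3$, since (3.3) is incompatible with $a_\alpha\to0$ when $\ell=2$.

Finally, the maps (2.1) are non-invertible and far from generic. It remains to determine whether a polynomial diffeomorphism of the plane can have exponentially many attracting periodic solutions.
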